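# The Capacity Region of MIMO Interference Channels with Weak Cross Links

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the entire capacity region of two classes of two-user Gaussian multiple-input-multiple-output interference channels (MIMO ICs) in which both cross links are weak. In the first class, the interference power is at most half the noise power and the signal-to-noise ratio per antenna is at least 70. In the second, the signal-to-noise ratio is arbitrary and the interference is below an explicit threshold. The channel matrices need not commute. The region is achieved by Gaussian superposition coding at one transmitter, successive decoding and time sharing. It follows that weak parallel channels are separable on the whole boundary of the region.

## I. Introduction

The capacity region of the Gaussian interference channel (IC) is known when interference is strong [1], [2]. When it is weak, the known exact results concern isolated boundary points. Treating interference as noise achieves the sum capacity of the scalar IC under noisy interference [3]–[5], and Tan and Jafar recently enlarged this regime [6]. The corner points were settled by Polyanskiy and Wu [7].

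The situation for the MIMO IC is similar. Shang, Chen, Kramer and Poor [8], [9] found the capacity region under strong interference, but only the sum capacity under noisy interference. The noisy-interference conditions were relaxed in [10], [11], and parallel channels were studied in [12]. Elsewhere on the boundary, the Han–Kobayashi region is known to be within one bit per receive antenna of capacity [13].

Away from the sum-capacity point, it pays to decode part of the interference. A matching converse must then be tight for a code that looks Gaussian in one observation and is partly decodable in another. Costa, Nair, Ng and Wang [14] proposed an extremal inequality for this purpose, but Liu [15] showed that it fails in general. Wydaeghe [16] recently gave a two-sided channel on which Gaussian Han–Kobayashi coding is suboptimal, so some restriction on the channel is necessary.

We consider the real MIMO IC

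$$
y_1=H_1x_1+H_2x_2+z_1,\qquad y_2=H_3x_1+H_4x_2+z_2. \tag{1}
$$

User $k$ has $t_k$ transmit antennas and average block power at most $P_k>0$. Each $z_k$ is standard Gaussian. The capacity region under vanishing average error is denoted by $\mathcal C$. We find $\mathcal C$ under explicit conditions that constrain the cross matrices only through their norms.

The converse averages many genie-aided bounds, and several of its ingredients are borrowed:

- Genies that are useless for Gaussian inputs come from [3]–[5].
- Auxiliary observations that are independent under Gaussian reference inputs, and incremental paths between entropies, were used for the scalar sum capacity in [6]. They are related to the auxiliary receivers of [17].
- The monotonicity in Lemma 1 is a form of the MMSE single-crossing property [18].
- The score projection in Lemma 5 is Blachman's [19].

The new step is to reveal the *interfering* codeword at many noise levels, so that the resulting losses telescope. The one remaining loss is covered by a gain collected along a path.

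Section II states the results and Section III proves them. Section IV gives an example and Section V concludes. We use the following notation.

- $A\preceq B$ means that $B-A$ is positive semidefinite. $|A|$ is the determinant and $\|A\|$ is the spectral norm.
- In the proofs, vectors stand for blocks of $n$ channel uses, and matrices act on each use. Entropies and mutual informations of blocks are divided by $n$. Logarithms are natural.
- $\mathrm{Cov}(a\mid b)=\frac1n\sum_t E\,\mathrm{Cov}(a_t\mid b)$ and $\langle a,b\rangle=\frac1n\sum_tE\,a_t^Tb_t$.
- If $a$ has density $p$, its score is $\rho_a=-\nabla\log p(a)$, and $J(a)=\mathrm{Cov}(\rho_a)$.

## II. Main Results

Let user 1 send a private layer with covariance $K$ and a common layer with covariance $W$. Let user 2 send one layer with covariance $S$. The triple is *feasible* if $K,W,S\succeq0$, $\mathrm{tr}(K+W)\le P_1$ and $\mathrm{tr}\,S\le P_2$. Define

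$$
\begin{aligned}
\Sigma_1&=I+H_2SH_2^T, & \Omega_1&=\Sigma_1+H_1KH_1^T,\\
\Sigma_2&=I+H_3KH_3^T, & \Omega_2&=\Sigma_2+H_4SH_4^T, & \bar\Omega&=\Omega_2+H_3WH_3^T,
\end{aligned}
$$

$$
r_p=\tfrac12\log\frac{|\Omega_1|}{|\Sigma_1|},\qquad
r_c=\tfrac12\log\frac{|\bar\Omega|}{|\Omega_2|},\qquad
r_2=\tfrac12\log\frac{|\Omega_2|}{|\Sigma_2|}.
$$

Let $\mathcal R_1$ be the set of nonnegative pairs with $R_1\le r_p+r_c$ and $R_2\le r_2$ for some feasible triple. Define $\mathcal R_2$ by exchanging the users.

Let $g_1$ and $g_2$ be the smallest eigenvalues of $H_1^TH_1$ and $H_4^TH_4$. For a direct matrix $H$, with $H^TH$ having eigenvalues $\lambda_i>0$, the water level $L$ at power $P$ solves $\sum_i(L-1/\lambda_i)^+=P$. We call $\delta\in(0,1]$ a *margin* if $|L\lambda_i-1|\ge\delta$ for every eigenvalue of both direct links. Our two conditions are as follows.

**(A)** $H_1$ and $H_4$ are square and invertible, and

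$$
\|H_3\|^2P_1\le\tfrac12,\qquad \|H_2\|^2P_2\le\tfrac12,\qquad g_kP_k\ge70\,t_k\quad(k=1,2).
$$

**(B)** $H_1$ and $H_4$ have full column rank, $\delta$ is a margin, and

$$
\|H_3\|^2(P_1+1/g_1)\le10^{-5}\delta^4,\qquad \|H_2\|^2(P_2+1/g_2)\le10^{-5}\delta^4 .
$$

**Theorem 1.** *If (A) or (B) holds, then $\mathcal C$ is the convex hull of $\mathcal R_1\cup\mathcal R_2$.*

*Remark 1:* A margin exists for all but at most $t_k-1$ values of each $P_k$. Fix any direct matrices of full column rank and any powers outside these values. Theorem 1 then gives the capacity region for all sufficiently small cross matrices. Water-filling may leave some modes unused, and the cross matrices may be singular.

*Remark 2:* The constants do not depend on the numbers of antennas. Condition (A) allows a fixed interference-to-noise ratio of $-3$ dB at arbitrarily high power.

**Theorem 2.** *Assume (A) or (B), and let $0<\theta\le1$. Every Karush–Kuhn–Tucker (KKT) point of*

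$$
F_\theta=\theta(r_p+r_c)+r_2
$$

*on the feasible set satisfies $F_\theta=\max_{\mathcal C}(\theta R_1+R_2)$. If $\theta>\frac12$, every KKT point has $W=0$.*

Thus the covariance optimization has no spurious stationary points. Only the user with the smaller weight splits its message. Treating interference as noise is optimal whenever the weights differ by a factor of less than two.

**Corollary 1.** *Assume (A) or (B). If all $H_j$ are diagonal, independent coding and decoding on the subchannels achieves $\mathcal C$. If (1) is the real representation of a complex channel, proper Gaussian inputs achieve $\mathcal C$.*

The separability result of [8, Theorem 8] and [12] concerns the sum rate. Corollary 1 covers the whole region.

## III. Proof of the Main Results

### A. Preliminaries

We use three standard facts. The first is the Gaussian entropy bound followed by the tangent bound for $\log|\cdot|$. For every $\Omega\succ0$,

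$$
h(a\mid b)\le\tfrac12\log|2\pi e\Omega|+\tfrac12\mathrm{tr}\big[\Omega^{-1}(\mathrm{Cov}(a\mid b)-\Omega)\big]. \tag{2}
$$

For the other two, let $o=Ax+z$, where $z$ is i.i.d. $\mathcal N(0,N)$ and independent of $x$, and $N\succ0$. Put $\Theta=A^TN^{-1}A$ and $M=\mathrm{Cov}(x\mid o)$. Both $I(x;o)$ and $M$ depend only on $\Theta$. The I-MMSE and de Bruijn identities [20] give

$$
dI(x;o)=\tfrac12\mathrm{tr}(M\,d\Theta),\qquad J(o)=N^{-1}-N^{-1}AMA^TN^{-1}, \tag{3}
$$

$$
dh(o)=\langle\rho_o,dA\,x\rangle+\tfrac12\mathrm{tr}(J(o)\,dN). \tag{4}
$$

Let $x$ be a zero-mean block with finitely many values, and fix a *reference* matrix $K\succeq0$. We call $o=Ax+z$ an *observation* of $x$. Its *reference covariance* is $\Sigma=AKA^T+N$, and its *level* is $A^T\Sigma^{-1}A$.

Two observations are *orthogonal* if together they form an observation with block-diagonal reference covariance. Their levels then add. Their noises are generally correlated. Put

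$$
\mathcal D_K=\{\Gamma\succeq0:\|K^{1/2}\Gamma K^{1/2}\|<1\}.
$$

**Lemma 1.**

(a) *Given $A$ and $\Sigma\succ0$, put $\Gamma=A^T\Sigma^{-1}A$ and $\xi=\|K^{1/2}\Gamma K^{1/2}\|$. Then $\Sigma-AKA^T\succeq(1-\xi)\Sigma$. An observation with matrix $A$ and reference covariance $\Sigma$ exists if and only if $\Gamma\in\mathcal D_K$. The level is an increasing function of $\Theta$.*

(b) *There are a function $\varphi$ and a symmetric matrix function $\Delta$ on $\mathcal D_K$ such that every observation of level $\Gamma$ satisfies*

$$
h(o)=\tfrac12\log|2\pi e\Sigma|+\varphi(\Gamma),\qquad J(o)=\Sigma^{-1}-\Sigma^{-1}A\Delta(\Gamma)A^T\Sigma^{-1}.
$$

*Moreover, $\varphi(0)=0$, $d\varphi=\frac12\mathrm{tr}(\Delta\,d\Gamma)$ and $\Delta(0)=\mathrm{Cov}(x)-K$.*

(c) *If $\Gamma\preceq\Gamma'$, then $\Delta(\Gamma)\succeq\Delta(\Gamma')$. If $\Lambda\succeq0$ and $\Lambda K=0$, then $\mathrm{tr}(\Lambda\Delta(\Gamma))\ge0$.*

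(d) *Let $o'=A'x+z'$ have reference covariance $\Sigma'$ and be orthogonal to an observation $o$ of level $\Gamma$. Then $\mathrm{Cov}(o'\mid o)=\Sigma'+A'\Delta(\Gamma)A'^T$.*

The proof is in the Appendix.

Now fix $\theta\in(0,1]$ and a KKT point $(K,W,S)$. Choose $U$ such that $U\Sigma_2U^T=I$ and

$$
UH_4SH_4^TU^T=\Pi=\mathrm{diag}(p_1,\dots,p_m,0,\dots,0),\qquad p_i>0 .
$$

Put $A=UH_3$ and $B=UH_4$. The subscript $a$ selects the first $m$ coordinates, and $b$ selects the rest. In particular $B_bS=0$. Define

$$
\Gamma_0=A^TA,\quad \Gamma_1=H_1^T\Omega_1^{-1}H_1,\quad \Gamma_2=A^T(I+\Pi)^{-1}A,\quad\bar\Gamma=H_3^T\bar\Omega^{-1}H_3,
$$

$$
T_a=B_a^T(I+\Pi_a)^{-1}B_a,\quad T_b=B_b^TB_b,\quad T=T_a+T_b=H_4^T\Omega_2^{-1}H_4,\quad\bar T=H_4^T\bar\Omega^{-1}H_4 .
$$

The KKT conditions, applied to $2F_\theta$, are

$$
\theta\bar\Gamma=\nu_1I-\Lambda_W,\qquad \theta\Gamma_1+(1-\theta)\Gamma_2-\Gamma_0=\Lambda_W-\Lambda_K, \tag{5}
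$$

$$
G:=\theta\bar T+(1-\theta)T-\theta H_2^T(\Sigma_1^{-1}-\Omega_1^{-1})H_2=\nu_2I-\Lambda_S. \tag{6}
$$

Here $\nu_k\ge0$, and $\nu_k=0$ unless the power constraint of user $k$ is active. The matrices $\Lambda_K,\Lambda_W,\Lambda_S$ are positive semidefinite, and $\Lambda_KK=\Lambda_WW=\Lambda_SS=0$.

We use the following constants.

- Under (A), let $\gamma=1$, $\beta=\frac14$, $c=\frac12$ and $\epsilon=0$.
- Under (B), let $q=\lceil120/\delta^2\rceil$, $\gamma=4q+2$, $\beta=1$, $c=4$ and $\epsilon=10^{-5}\delta^4$. Then $\gamma\epsilon\le\delta^2/200$.

**Lemma 2.**

(a) *At every feasible point, $\Gamma_1\succ0$, $\Gamma_1\succeq(\gamma+1)\Gamma_0$ and $\gamma\Gamma_0\in\mathcal D_K$. Under (B), also $\Gamma_0\preceq2\epsilon\Gamma_1$, $\|K^{1/2}\Gamma_0K^{1/2}\|\le\epsilon$ and $\|H_2\|^2I\preceq\epsilon(1+\epsilon)T$.*

(b) *At a KKT point under (A), the block $b$ is empty and every $p_i\ge30$. At a KKT point under (B), every $p_i\ge\delta/2$ and $\Lambda_S\succeq(\delta/3)T_b$.*

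This lemma is also proved in the Appendix.

Let $x_1,x_2$ be the independent codewords of any code. We subtract their means, which preserves mutual informations and does not increase power. Let $(\varphi,\Delta)$ be given by Lemma 1 for $x_1$ with reference $K$. Let $(\psi,\Delta_2)$ be given by it for $x_2$ with reference $S$. Define

$$
\Delta_*=\Delta(\gamma\Gamma_0),\qquad D(s)=\Delta(s\Gamma_0)-\Delta_*\quad(0\le s\le\gamma),
$$

$$
Q=\mathrm{Cov}(x_2)-S,\qquad \chi(\Gamma)=\tfrac12\mathrm{tr}(\Gamma Q)-\psi(\Gamma),\qquad\Gamma_s=\frac{T_a}{2(1+\beta)} .
$$

By Lemma 1, $D(s)$ is positive semidefinite and nonincreasing. Also $\chi$ is nonnegative and nondecreasing, since $Q=\Delta_2(0)$. Note that $\mathrm{tr}(T_bQ)\ge0$, and that

$$
\varphi(s\Gamma_0)=\tfrac s2\mathrm{tr}(\Gamma_0\Delta_*)+\tfrac12\int_0^s\mathrm{tr}(\Gamma_0D(u))\,du. \tag{7}
$$

All auxiliary noises below are i.i.d. over time and independent of both inputs.

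### B. A Bound at Receiver 1

**Lemma 3.**

$$
\begin{aligned}
I(x_1;y_1)\le{}&r_p+\tfrac12\mathrm{tr}(\Gamma_1\Delta_*)+\tfrac12\int_0^\gamma\mathrm{tr}(\Gamma_0D(s))\,ds\\
&-\tfrac12\mathrm{tr}\big[H_2^T(\Sigma_1^{-1}-\Omega_1^{-1})H_2Q\big]+\chi(\Gamma_s)+\epsilon\,\mathrm{tr}(T_bQ).
\end{aligned}\tag{8}
$$

*Proof.* Put $C=\sqrt\gamma\,A(H_1^TH_1)^{-1}H_1^T$. Give receiver 1 the signal $s_1=CH_1x_1+n_1$, where

$$
\mathrm{Cov}(n_1)=N_1=I-\gamma AKA^T,\qquad E[n_1z_1^T]=C\Sigma_1 .
$$

Under either condition, $\|C\|^2\le1/140$, $\|\Sigma_1\|\le3/2$ and $N_1\succeq\frac23I$. For the last bound under (A), use $I-AKA^T=UU^T$ and $\|\Sigma_2\|\le3/2$. Hence

$$
\mathrm{Cov}(z_1\mid n_1)=I-\Sigma_1C^TN_1^{-1}C\Sigma_1\succeq0.97\,I,
$$

so the noise $n_1$ exists. Also $\Phi:=N_1-C\Sigma_1C^T=I-C\Omega_1C^T\succ0$.

The observation $s_1$ has reference covariance $I$ and level $\gamma\Gamma_0$. Put $e=y_1-\Omega_1C^Ts_1$. Then

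$$
I(x_1;y_1)\le I(x_1;y_1,s_1)=h(s_1)+h(e\mid s_1)-h(H_2x_2+z_1,n_1). \tag{9}
$$

The vector $e-H_2x_2$ is an observation of $x_1$ with matrix $(I-\Omega_1C^TC)H_1$, and it is orthogonal to $s_1$. Put $\Omega_e=\Omega_1-\Omega_1C^TC\Omega_1$. Then

$$
|\Omega_e|=|\Omega_1||\Phi|,\qquad \Omega_e^{-1}=\Omega_1^{-1}+C^T\Phi^{-1}C,\qquad I-\Omega_1C^TC=\Omega_e\Omega_1^{-1}.
$$

Lemma 1(d) and (2) give

$$
h(e\mid s_1)\le\tfrac12\log|2\pi e\Omega_e|+\tfrac12\mathrm{tr}[(\Gamma_1-\gamma\Gamma_0)\Delta_*]+\tfrac12\mathrm{tr}(H_2^T\Omega_e^{-1}H_2Q).
$$

The pair $(H_2x_2+z_1,n_1)$ is an observation of $x_2$. Its reference covariance has determinant $|\Sigma_1||\Phi|$, and its level is

$$
\Gamma'=H_2^T(\Sigma_1^{-1}+C^T\Phi^{-1}C)H_2=H_2^T\big(H_2SH_2^T+\mathrm{Cov}(z_1\mid n_1)\big)^{-1}H_2 .
$$

Substituting into (9) and using (7) gives (8) with $\chi(\Gamma')$ in place of its last two terms.

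It remains to bound $\chi(\Gamma')$. Under (A), Lemma 1(a) gives $\Gamma'\preceq(S+1.94P_2I)^{-1}$. Moreover

$$
T^{-1}=S+(B^TB)^{-1}\preceq S+\frac{3}{2g_2}I .
$$

Since $S\preceq P_2I$ and $g_2P_2\ge70$, it follows that $\Gamma'\preceq\frac25T=\Gamma_s$.

Under (B), Lemma 2(a) gives $\Gamma'\preceq2\epsilon T\preceq\Gamma_s+2\epsilon T_b$. The last matrix is in $\mathcal D_S$, because $\Gamma_s\preceq T$ and $T_bS=0$. By Lemma 1(c), $\psi$ does not decrease in the direction $T_b$. Hence, in both cases, $\chi(\Gamma')\le\chi(\Gamma_s)+\epsilon\,\mathrm{tr}(T_bQ)$. ∎

### C. Two Bounds at Receiver 2

The first bound corresponds to the total rate that receiver 2 can decode.

**Lemma 4.**

$$
\begin{aligned}
I(x_2;y_2)\le{}&r_2+r_c+\tfrac12\mathrm{tr}[\bar\Gamma(\Delta(0)-W)]+\tfrac12\mathrm{tr}(\bar TQ)\\
&-\tfrac12\mathrm{tr}(\Gamma_0\Delta_*)-\tfrac12\int_0^1\mathrm{tr}(\Gamma_0D(s))\,ds .
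\end{aligned}\tag{10}
$$

*Proof.* Write $I(x_2;y_2)=h(y_2)-h(H_3x_1+z_2)$. Apply (2) with $\Omega=\bar\Omega$ to the first term. Apply Lemma 1(b) and (7) to the second. ∎

The second bound corresponds to the rate after the common layer has been removed. For $i\le m$ put $d_i(s)=[AD(s)A^T]_{ii}$. These functions are nonnegative and nonincreasing. Under (B), put $\bar d=\int_1^2\sum_id_i(s)\,ds$ and $\eta=\delta^2\bar d/60$. Under (A), put $\eta=0$.

**Lemma 5.**

$$
I(x_2;y_2)\le r_2+\tfrac12\mathrm{tr}(TQ)-\tfrac12\mathrm{tr}[(\Gamma_0-\Gamma_2)\Delta_*]-\chi(\Gamma_s)+\tfrac{\gamma\epsilon}2\mathrm{tr}(T_bQ)-\eta. \tag{11}
$$

*Proof.* **Step 1: a path.** For $\frac12\le\tau\le1$, let $v_\tau$ be the observation of $x_1$ with matrix $A$ and reference covariance

$$
\Sigma_\tau=\tau I+\tau(1-\tau)\Pi .
$$

Its level $\Gamma_\tau=A^T\Sigma_\tau^{-1}A$ satisfies

$$
\begin{aligned}
\text{(A):}&\quad \Gamma_\tau\preceq\Gamma_0\ \text{ for all }\tau,\quad \Gamma_\tau\preceq\tfrac12\Gamma_0\ \text{ for }\tau\le0.96;\\
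\text{(B):}&\quad\Gamma_\tau\preceq\Gamma_0/\tau .
\end{aligned}\tag{12}
$$

In particular $\Gamma_\tau\preceq\gamma\Gamma_0$, so this observation exists. Put $y_\tau=v_\tau+\tau Bx_2$ and $f(\tau)=h(y_\tau)-h(v_\tau)$. Then $f(1)=I(x_2;y_2)$.

Write $\rho_v,\rho_y$ for the two scores, and put $R=\rho_v-\rho_y$. Independence gives $E[\rho_v\mid y_\tau]=\rho_y$, so $R$ is uncorrelated with $\rho_y$. Also $\rho_v$ is uncorrelated with $x_2$. By (4),

$$
\begin{aligned}
f'(\tau)&=-\langle R,Bx_2\rangle-\tfrac12\langle R,(I+(1-2\tau)\Pi)R\rangle\\
&=-\langle R,Bx_2-\tau\Pi\rho_v\rangle-\tfrac12\langle R,(I+\Pi)R\rangle\\
&\le\tfrac12\mathrm{tr}\big[(I+\Pi)^{-1}\big(\Pi+BQB^T+\tau^2\Pi J(v_\tau)\Pi\big)\big].
\end{aligned}
$$

The last step completes the square. Now substitute Lemma 1(b) for $J(v_\tau)$. With

$$
w_i(\tau)=\frac{p_i^2}{(1+p_i)(1+(1-\tau)p_i)^2},
$$

we obtain

$$
f'(\tau)\le\tfrac12\sum_i\frac{p_i}{1+(1-\tau)p_i}+\tfrac12\mathrm{tr}(TQ)-\tfrac12\sum_iw_i(\tau)[A\Delta(\Gamma_\tau)A^T]_{ii}.
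$$

Put $r_0=\frac12\sum_i\log\frac{2(1+p_i)}{2+p_i}$. Integration gives

$$
f(1)\le f(\tfrac12)+r_2-r_0+\tfrac14\mathrm{tr}(TQ)-\tfrac12\sum_i\int_{1/2}^1w_i(\tau)[A\Delta(\Gamma_\tau)A^T]_{ii}\,d\tau. \tag{13}
$$

**Step 2: two genies at the end of the path.** Set $\tau=\frac12$ and drop the subscript $\tau$. Put $\Sigma'=(2I+\Pi_a)/4$ and $\Omega'=(I+\Pi_a)/2$, and fix $\kappa\in[0,\gamma-c]$.

Extend $v$ to an observation $(v_a,n_2,v_b,u)$ of $x_1$ with matrices $(A_a,0,A_b,\sqrt\kappa A)$ and reference covariance

$$
\mathrm{diag}\left(\begin{bmatrix}\Sigma'&\Sigma'\\ \Sigma'&\Sigma'+\beta\Omega'\end{bmatrix},\ \tfrac12I,\ I\right).
$$

Its level is $A_a^T\mathrm{diag}(b_i)A_a+2A_b^TA_b+\kappa\Gamma_0$, where

$$
b_i=\frac4{2+p_i}+\frac2{\beta(1+p_i)}\le c .
$$

This level is at most $(\kappa+c)\Gamma_0\preceq\gamma\Gamma_0$, so the extension exists.

Give receiver 2 both $u$ and $s_2=\frac12B_ax_2+n_2$. Put $e=y_a-s_2/(1+\beta)$. Since $u$ is independent of $x_2$,

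$$
\begin{aligned}
f(\tfrac12)&\le I(x_2;y,s_2\mid u)=h(y,s_2\mid u)-h(v,n_2\mid u)\\
&\le h(s_2)+h(e\mid u)-h(v_a,n_2\mid v_b,u)+\big[h(y_b\mid u)-h(v_b\mid u)\big].
\end{aligned}\tag{14}
$$

We bound the four terms in turn. First, $s_2$ is an observation of $x_2$ with reference covariance $(1+\beta)\Omega'$ and level $\Gamma_s$. Thus

$$
h(s_2)=\tfrac12\log|2\pi e(1+\beta)\Omega'|+\tfrac12\mathrm{tr}(\Gamma_sQ)-\chi(\Gamma_s).
$$

Second,

$$
e=\frac{\beta}{2(1+\beta)}B_ax_2+\Big(v_a-\frac{n_2}{1+\beta}\Big).
$$

The last term is an observation of $x_1$ with matrix $A_a$, and it is orthogonal to $u$. Apply Lemma 1(d) and (2) with $\Omega=\beta\Omega'/(1+\beta)$. Writing $a_i=2(1+1/\beta)/(1+p_i)$, we get

$$
h(e\mid u)\le\tfrac12\log\Big|\frac{2\pi e\beta\,\Omega'}{1+\beta}\Big|+\tfrac\beta2\mathrm{tr}(\Gamma_sQ)+\tfrac12\sum_ia_i[A\Delta(\kappa\Gamma_0)A^T]_{ii}.
$$

Third, by Lemma 1(b) the conditional entropy is a constant plus an increment of $\varphi$ in the direction $A_a^T\mathrm{diag}(b_i)A_a$. This increment is taken over levels at most $(\kappa+c)\Gamma_0$. Lemma 1(c) therefore gives

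$$
h(v_a,n_2\mid v_b,u)\ge\tfrac12\log\big(|2\pi e\Sigma'|\,|2\pi e\beta\Omega'|\big)+\tfrac12\sum_ib_i[A\Delta((\kappa+c)\Gamma_0)A^T]_{ii}.
$$

Fourth, the bracket in (14) is present only under (B). It equals $I(x_2;y_b,u)$, which is at most $I(x_2;y_b,u\mid x_1)$. By Lemmas 1(a) and 2(a), the noise covariance of $(v_b,u)$ is at least $(1-\gamma\epsilon)\,\mathrm{diag}(\frac12I,I)$. Hence the bracket is at most

$$
\frac{\mathrm{tr}(T_bQ)}{4(1-\gamma\epsilon)}\le\Big(\frac14+\frac{\gamma\epsilon}2\Big)\mathrm{tr}(T_bQ).
$$

The determinant terms add up to $r_0$, and $(1+\beta)\Gamma_s=T_a/2$. Thus

$$
\begin{aligned}
f(\tfrac12)\le{}&r_0+\tfrac14\mathrm{tr}(TQ)-\chi(\Gamma_s)+\tfrac{\gamma\epsilon}2\mathrm{tr}(T_bQ)\\
&-\tfrac12\sum_i(b_i-a_i)[A\Delta_*A^T]_{ii}+\tfrac12\sum_i\big(a_id_i(\kappa)-b_id_i(\kappa+c)\big).
\end{aligned}\tag{15}
$$

**Step 3: averaging over the genie.** We have

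$$
\int_{1/2}^1w_i=\frac{p_i^2}{(1+p_i)(2+p_i)},\qquad b_i-a_i=\frac{2p_i}{(1+p_i)(2+p_i)} .
$$

These two quantities add up to $p_i/(1+p_i)$. So the terms in $\Delta_*$ from (13) and (15) total $-\frac12\mathrm{tr}[(\Gamma_0-\Gamma_2)\Delta_*]$. To prove (11), it remains to show that

$$
\tfrac12\sum_ia_i\big(d_i(\kappa)-d_i(\kappa+c)\big)-\tfrac12\sum_i\int_{1/2}^1w_i(\tau)\big[A(\Delta(\Gamma_\tau)-\Delta_*)A^T\big]_{ii}\,d\tau\le-\eta \tag{16}
$$

holds on average over a suitable choice of $\kappa$.

Under (A), take $\kappa=\frac12$. Here $a_i=10/(1+p_i)$, and

$$
(1+p_i)\int_{1/2}^{0.96}w_i=\frac{p_i}{1+0.04p_i}-\frac{p_i}{1+0.5p_i}>10 .
$$

The inequality holds because the middle expression increases with $p_i$ and exceeds 11 at $p_i=30$. Together with (12), this proves (16).

Under (B), average over $\kappa=2,6,\dots,4q-2$. The first sum in (16) telescopes. Since $a_i\le4$, its average is at most

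$$
\frac2q\sum_id_i(2)\le\frac{\delta^2}{60}\,\bar d .
$$

By (12), the second sum is at least $\frac12\sum_i\int_{1/2}^1w_i(\tau)d_i(1/\tau)\,d\tau$. Both factors in the integrand are nondecreasing in $\tau$. Also $\int w_i\ge\delta^2/15$, because $p_i\ge\delta/2$. Applying Chebyshev's integral inequality twice bounds this sum below by

$$
\frac{\delta^2}{15}\sum_i\int_1^2\frac{d_i(s)}{s^2}\,ds\ge\frac{\delta^2}{30}\,\bar d .
$$

This proves (16). ∎

### D. Proof of Theorem 2

If $\theta>\frac12$, then (5) and Lemma 2(a) give

$$
\Lambda_W\succeq\theta\Gamma_1-\Gamma_0\succeq(\theta-\tfrac12)\Gamma_1\succ0 .
$$

Hence $W=0$, so that $r_c=0$, $\bar\Gamma=\Gamma_2$ and $\bar T=T$.

For general $\theta$, put $\omega=\min\{\theta,1-\theta\}$ and $\Lambda=\Lambda_W+(\theta-\omega)\bar\Gamma\succeq0$. Either $\omega=\theta$ or $W=0$. In both cases (5) gives

$$
\omega\bar\Gamma=\nu_1I-\Lambda,\qquad \theta\Gamma_1-\Gamma_0+(1-\omega)\Gamma_2=\Lambda-\Lambda_K,\qquad\Lambda W=0. \tag{17}
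$$

Add (8), (10) and (11) with weights $\theta$, $\omega$ and $1-\omega$. The terms in $\chi(\Gamma_s)$ can be dropped, because $\theta\le1-\omega$. This gives

$$
\theta I(x_1;y_1)+I(x_2;y_2)\le F_\theta+E_1+E_2+E_3-(1-\omega)\eta, \tag{18}
$$

where

$$
\begin{aligned}
E_1&=\tfrac12\mathrm{tr}[(\nu_1I-\Lambda)(\Delta(0)-W)]+\tfrac12\mathrm{tr}[(\Lambda-\Lambda_K)\Delta_*],\\
E_2&=\tfrac12\mathrm{tr}(GQ)+(\tfrac\gamma2+1)\epsilon\,\mathrm{tr}(T_bQ),\\
E_3&=\tfrac\theta2\int_0^\gamma\mathrm{tr}(\Gamma_0D(s))\,ds-\tfrac\omega2\int_0^1\mathrm{tr}(\Gamma_0D(s))\,ds .
\end{aligned}
$$

The power constraint and complementary slackness give $\nu_1\mathrm{tr}(\Delta(0)-W)\le0$. Lemma 1(c) gives $\mathrm{tr}(\Lambda_K\Delta_*)\ge0$. Therefore

$$
E_1\le-\tfrac12\mathrm{tr}(\Lambda D(0)).
$$

In the same way, (6) gives $\mathrm{tr}(GQ)\le-\mathrm{tr}(\Lambda_S\mathrm{Cov}(x_2))$. Thus $E_2\le0$ under (A). Under (B), $E_2\le0$ follows from Lemma 2(b) and $(\frac\gamma2+1)\epsilon\le\delta/6$.

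It now suffices to show that

$$
E_3\le\tfrac12\mathrm{tr}(\Lambda D(0))+(1-\omega)\eta. \tag{19}
$$

*Case 1: $\theta>\frac12$.* Since $\omega\le\theta$ and $D(s)\preceq D(0)$, we have $E_3\le\frac12(\theta\gamma-\omega)\mathrm{tr}(\Gamma_0D(0))$. By (17) and Lemma 2(a),

$$
\Lambda\succeq\theta\Gamma_1-\Gamma_0\succeq(\theta\gamma-\omega)\Gamma_0 .
$$

Hence (19) holds.

*Case 2: $\theta\le\frac12$ under (A).* Here $\omega=\theta$ and $\gamma=1$, so $E_3=0$.

*Case 3: $\theta\le\frac12$ under (B).* By (17),

$$
\theta(\Gamma_1-\Gamma_0)\preceq\Lambda+(1-\theta)(\Gamma_0-\Gamma_2).
$$

We have $\Gamma_0\preceq3\epsilon(\Gamma_1-\Gamma_0)$ by Lemma 2(a), and $\Gamma_0-\Gamma_2\preceq A_a^TA_a$. Since $D$ is nonincreasing,

$$
E_3\le\frac\gamma2\int_1^2\mathrm{tr}(\theta\Gamma_0D(s))\,ds\le\frac{3\gamma\epsilon}2\big[\mathrm{tr}(\Lambda D(0))+(1-\theta)\bar d\,\big].
$$

This implies (19), because $3\gamma\epsilon/2\le\delta^2/60$.

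Thus the right side of (18) is at most $F_\theta$, for every block length and every code. Fano's inequality gives $\theta R_1+R_2\le F_\theta$ on $\mathcal C$.

For achievability, take any feasible triple and use independent Gaussian codebooks. Receiver 2 decodes the common layer at rate $r_c=\frac12\log|I+W\Gamma_2|$, treating everything else as noise. Receiver 1 can do the same, because $\Gamma_1\succeq\Gamma_0\succeq\Gamma_2$. After subtracting this layer, the receivers decode their private layers at rates $r_p$ and $r_2$. Hence $\mathcal R_1\subseteq\mathcal C$, and the bound $F_\theta$ is attained. ∎

### E. Proof of Theorem 1 and Corollary 1

Conditions (A) and (B) are symmetric in the users. Hence $\mathcal C$ contains $\mathcal R_2$ as well as $\mathcal R_1$, and by time sharing it contains their convex hull.

A maximizer of $F_\theta$ exists by compactness, and it is a KKT point. By Theorem 2 and its mirror image, $\mathcal C$ and this convex hull have the same support function for all positive weights. Both sets are compact, convex and closed under decreasing the rates. They are therefore equal, which proves Theorem 1.

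For diagonal channels, maximize $F_\theta$ over diagonal triples. The gradients at the maximizer are diagonal, so it is also a KKT point of the unrestricted problem. By Theorem 2 it is optimal. The rates then split into sums over the subchannels. Since $\Gamma_1\succeq\Gamma_2$ holds entry by entry, each common layer can be decoded within its own subchannel.

For complex channels, use the same argument with the covariances that commute with multiplication by $\sqrt{-1}$. ∎

## IV. Example

Take two antennas at every terminal, $H_1=H_4=I$ and $P_1=P_2=140$. Let $H_3=\mathrm{diag}(1,\frac12)/\sqrt{280}$, and let $H_2$ be any matrix with $\|H_2\|^2\le1/280$. Condition (A) holds.

User 2 reaches its single-user capacity $\log71\approx4.263$ nats only with $S=70I$ and with no undecoded interference. Treating interference as noise therefore forces $R_1=0$ at this rate.

Theorem 1 instead gives the corner point with $K=0$ and $W=\mathrm{diag}(140,0)$. Its first coordinate is

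$$
R_1=\tfrac12\log\Big(1+\frac1{142}\Big)\approx0.0035\text{ nats}.
$$

So the common layer is needed, and it is beamed toward the strongest direction of the cross link. The rest of the boundary is traced by solving (5)–(6), and their mirror image, for $0<\theta\le1$.

## V. Conclusion

Under either (A) or (B), Gaussian superposition coding achieves the entire capacity region of the two-user MIMO IC, and every KKT point of the covariance problem is optimal.

These results do not settle the general weak IC. They do not cover direct links with more transmit than receive antennas, or powers at which an eigenmode lies exactly at the water level (when (A) fails). Nor do they cover channels on which power control across time is needed, as in Costa's scheme for the Z channel [21]. The constant in (B) is conservative and has not been optimized.

## Appendix

### A. Proof of Lemma 1

The matrices $\Sigma^{-1/2}AKA^T\Sigma^{-1/2}$ and $K^{1/2}\Gamma K^{1/2}$ have the same nonzero eigenvalues. This gives the first two claims of (a). The Woodbury identity gives

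$$
\Gamma=\Theta(I+K\Theta)^{-1},\qquad |\Sigma|=|N|\,|I+K\Theta|,\qquad d\Theta=(I+\Theta K)\,d\Gamma\,(I+K\Theta).
$$

Thus $\Theta\mapsto\Gamma$ is a bijection from the positive semidefinite cone onto the convex set $\mathcal D_K$. It preserves order in both directions. This completes (a).

Define

$$
\varphi(\Gamma)=I(x;o)-\tfrac12\log|I+K\Theta|,\qquad \Delta(\Gamma)=(I+K\Theta)M(I+\Theta K)-K-K\Theta K .
$$

The entropy formula and the values at zero are immediate. The formula for $d\varphi$ follows from (3) and the expression for $d\Theta$. It extends to singular $\Theta$ by continuity. The formula for $J(o)$ follows from (3), using

$$
N^{-1}A=\Sigma^{-1}A(I+K\Theta),\qquad N^{-1}AKA^T\Sigma^{-1}=N^{-1}-\Sigma^{-1}.
$$

This proves (b).

For (c), put

$$
w=x-KA^TN^{-1}z=(I+K\Theta)x-KA^TN^{-1}o .
$$

Then $\mathrm{Cov}(w\mid o)=\Delta+K+K\Theta K$ and $\mathrm{Cov}(w)=\mathrm{Cov}(x)+K\Theta K$. Therefore

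$$
\Delta(\Gamma)=\mathrm{Cov}(x)-K-\mathrm{Cov}(E[w\mid o]).
$$

Any larger $\Theta$ can be realized by appending to $o$ an observation with independent noise. This changes $w$ by a zero-mean term that is independent of $o$. So $E[w\mid o]$ is a conditional expectation of the corresponding estimate at the higher level, and its covariance is smaller. This proves monotonicity. If $\Lambda K=0$, the definition of $\Delta$ gives $\mathrm{tr}(\Lambda\Delta)=\mathrm{tr}(\Lambda M)\ge0$.

For (d), orthogonality means $E[z'z^T]=-A'KA^T$. Regressing $z'$ on $z$ gives $o'=A'w+z''$. Here $z''$ is independent of $(x,z)$ and has covariance $\Sigma'-A'(K+K\Theta K)A'^T$. The formula for $\mathrm{Cov}(w\mid o)$ completes the proof. ∎

### B. Proof of Lemma 2

(a) We have

$$
\Gamma_1^{-1}=K+(H_1^T\Sigma_1^{-1}H_1)^{-1}\preceq K+\frac{\|\Sigma_1\|}{g_1}I,\qquad T^{-1}=S+(B^TB)^{-1}\preceq S+\frac{\|\Sigma_2\|}{g_2}I .
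$$

Under (A), $\Gamma_0$ is the level of $H_3x_1+z_2$. Hence $\Gamma_0\in\mathcal D_K$, and $\Gamma_0\preceq(K+2P_1I)^{-1}$ by Lemma 1(a). Since $2\Gamma_1^{-1}\preceq2K+(3/g_1)I\preceq K+2P_1I$, we get $\Gamma_1\succeq2\Gamma_0$.

Under (B), $\|\Sigma_k\|\le1+\epsilon$. The displayed bounds give

$$
\Gamma_0\preceq\|H_3\|^2I\preceq\epsilon(1+\epsilon)\Gamma_1,\qquad\|H_2\|^2I\preceq\epsilon(1+\epsilon)T .
$$

Also $\|K^{1/2}\Gamma_0K^{1/2}\|\le\|H_3\|^2P_1\le\epsilon$. The remaining claims follow from $\gamma\epsilon\le1/200$.

(b) Since $\bar T\preceq T$, equation (6) gives

$$
\bar T-\|H_2\|^2I\preceq G\preceq T,\qquad G\preceq\nu_2I,\qquad GS=\nu_2S .
$$

Under (A), $\nu_2P_2=\mathrm{tr}(GS)\le\mathrm{tr}(TS)\le t_2$. Hence $\bar T\preceq(t_2+\frac12)I/P_2$, and

$$
\bar\Omega\succeq\frac{g_2P_2}{t_2+1/2}\,I\succeq46.5\,I .
$$

Since $\bar\Omega\preceq\frac32I+H_4SH_4^T$ and $\Sigma_2\preceq\frac32I$, it follows that $\Pi\succeq30I$.

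Under (B), $\bar T\succeq T/(1+\epsilon)$, so $(1-3\epsilon)T\preceq G\preceq T$. Thus $\nu_2>0$ and $\mathrm{tr}\,S=P_2$. Put

$$
\ell=1/\nu_2,\qquad N=(H_4^TH_4)^{-1},\qquad N'=G^{-1}-S .
$$

On the range of $S$ we have $N'=\ell I-S$, and on its kernel $N'\succeq\ell I$. So $S=(\ell I-N')^+$. The bounds on $G$ give $N'\succeq(B^TB)^{-1}\succeq N$, and in particular $S\preceq\ell I$. They also give

$$
N'\preceq(1+5\epsilon)N+5\epsilon S\preceq(1+5\epsilon)N+5\epsilon\ell I .
$$

The ordered eigenvalues of $N$ and $N'$ therefore satisfy $n_i\le n_i'\le(1+5\epsilon)n_i+5\epsilon\ell$. Comparing

$$
\sum_i(\ell-n_i')^+=P_2=\sum_i(L-n_i)^+
$$

yields $(1-10\epsilon)\ell\le L\le\ell$.

By the definition of the margin, each $n_i$ is either at most $L/(1+\delta)$ or at least $(1+\delta)L$. Since $\epsilon\le\delta/60$, each $n_i'$ is either at most $\ell/(1+\delta/2)$ or at least $(1+\delta/2)\ell$.

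The $p_i$ are the nonzero eigenvalues of $S^{1/2}B^TBS^{1/2}$. This matrix dominates $S^{1/2}N'^{-1}S^{1/2}$, which has the same range. The nonzero eigenvalues of the latter are $(\ell-n_i')/n_i'\ge\delta/2$. Hence $p_i\ge\delta/2$.

Finally, let $E$ be the orthogonal projection onto the kernel of $S$. On this kernel, $\nu_2I\succeq(1+\delta/2)G$. Since $ET_bE=T_b$,

$$
\Lambda_S\succeq\tfrac\delta2EGE\succeq\tfrac\delta2(1-3\epsilon)T_b\succeq\tfrac\delta3T_b .\qquad∎
$$

## References

[1] T. S. Han and K. Kobayashi, "A new achievable rate region for the interference channel," *IEEE Trans. Inf. Theory*, 1981.

[2] H. Sato, "The capacity of the Gaussian interference channel under strong interference," *IEEE Trans. Inf. Theory*, 1981.

[3] X. Shang, G. Kramer and B. Chen, "A new outer bound and the noisy-interference sum-rate capacity for Gaussian interference channels," *IEEE Trans. Inf. Theory*, 2009.

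[4] A. S. Motahari and A. K. Khandani, "Capacity bounds for the Gaussian interference channel," *IEEE Trans. Inf. Theory*, 2009.

[5] V. S. Annapureddy and V. V. Veeravalli, "Gaussian interference networks: Sum capacity in the low-interference regime and new outer bounds on the capacity region," *IEEE Trans. Inf. Theory*, 2009.

[6] S. Tan and S. A. Jafar, "An exact universal noisy-interference region in reduced parameters for the two-user Gaussian interference channel," arXiv:2612.33640, 2026.

[7] Y. Polyanskiy and Y. Wu, "Wasserstein continuity of entropy and outer bounds for interference channels," *IEEE Trans. Inf. Theory*, 2016.

[8] X. Shang, B. Chen, G. Kramer and H. V. Poor, "On the capacity of MIMO interference channels," arXiv:0807.1543, 2008.

[9] X. Shang, B. Chen, G. Kramer and H. V. Poor, "Capacity regions and sum-rate capacities of vector Gaussian interference channels," *IEEE Trans. Inf. Theory*, 2010.

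[10] V. S. Annapureddy and V. V. Veeravalli, "Sum capacity of MIMO interference channels in the low interference regime," *IEEE Trans. Inf. Theory*, 2011.

[11] X. Shang and H. V. Poor, "Noisy-interference sum-rate capacity for vector Gaussian interference channels," arXiv:1108.0870, 2011.

[12] X. Shang, B. Chen, G. Kramer and H. V. Poor, "Noisy-interference sum-rate capacity of parallel Gaussian interference channels," arXiv:0903.0595, 2009.

[13] E. Telatar and D. Tse, "Bounds on the capacity region of a class of interference channels," *Proc. IEEE ISIT*, 2007.

[14] M. Costa, C. Nair, D. Ng and Y. N. Wang, "On the structure of certain non-convex functionals and the Gaussian Z-interference channel," *Proc. IEEE ISIT*, 2020.

[15] J. Liu, "Stability of the Gaussian stationary point in the Han–Kobayashi region for Z-interference channels," arXiv:2209.00163, 2022.

[16] R. Wydaeghe, "A counterexample to the conjectured optimality of Gaussian Han–Kobayashi coding," arXiv:2612.24778, 2026.

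[17] A. Gohari and C. Nair, "Outer bounds for multiuser settings: The auxiliary receiver approach," *IEEE Trans. Inf. Theory*, 2022.

[18] R. Bustin, M. Payaró, D. P. Palomar and S. Shamai, "On MMSE crossing properties and implications in parallel vector Gaussian channels," *IEEE Trans. Inf. Theory*, 2013.

[19] N. M. Blachman, "The convolution inequality for entropy powers," *IEEE Trans. Inf. Theory*, 1965.

[20] D. P. Palomar and S. Verdú, "Gradient of mutual information in linear vector Gaussian channels," *IEEE Trans. Inf. Theory*, 2006.

[21] M. H. M. Costa, "Noisebergs in Z-Gaussian interference channels," *Proc. Information Theory and Applications Workshop*, 2011.
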